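\documentclass[11pt]{article}
\usepackage[top=0.75in,bottom=1in,left=3cm,right=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{\textbf{K-energy for Liouville systems on the sphere:\\ Uniqueness and stability}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Liouville systems on the two-sphere with a symmetric nonnegative coupling matrix and any finite number of cone points of angle less than $2\pi$. We prove that a solution is unique up to M\"obius transformations, and that one exists if and only if finitely many explicit numerical conditions hold. This extends the theorem of Troyanov and Luo-Tian from one equation to systems. The coupling matrix may be indefinite or singular. Following the work of Futaki-Shi on coupled cscK metrics, we write the energy of the system as a sum of K-energies and Deligne pairings, and show that it is convex when each component moves along its own weak geodesic. As a corollary, we obtain a uniqueness theorem for mean field systems in which the mass bound $8\pi$ is optimal.
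\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}
Metrics of constant curvature with cone points are among the oldest canonical metrics. On the sphere, with at least three cone points and all angles less than $2\pi$, their theory is complete. Troyanov \cite{Tro} constructed such a metric when each angle defect is smaller than the sum of the others. Luo and Tian \cite{LT} proved that this condition is necessary and that the metric is unique. Another proof of uniqueness, by convexity along geodesics of K\"ahler potentials, is contained in \cite{Bern}.

A \emph{Liouville system} replaces the single metric by several, each of which is curved by the areas of the others. Such systems describe equilibria of vortices or of self-attracting populations with several species, and appear as blow-up limits in Chern-Simons theory; see \cite{CK,CSW,SW,LZ1}.

They are formulated as follows. Let $X=\PP^1$, $I=\{1,\dots,N\}$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Let $A=(a_{ij})$ be a symmetric matrix with $a_{ij}\geq0$. We assume that $A$ is irreducible, that is, the graph on $I$ with an edge wherever $a_{ij}>0$ is connected; otherwise the system splits. Fix areas $\rho_i>0$ and measures
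\begin{equation}\label{theta}
\theta_i=\eta_i+\sum_{p}\beta_i(p)\,\delta_p,\qquad \eta_i\geq 0,\quad 0\leq\beta_i(p)<1,
\end{equation}
where $\eta_i$ is a smooth form and the sum is finite. The system for area forms $\omega_1,\dots,\omega_N$ is
\begin{equation}\label{LS}
\Ric(\omega_i)=\sum_{j}a_{ij}\,\omega_j+\theta_i,\qquad \int_X\omega_i=\rho_i\qquad(i\in I).
\end{equation}
Thus $\omega_i$ has cone angle $2\pi(1-\beta_i(p))$ at $p$. Writing $|\theta_i|=\theta_i(X)$, the Gauss-Bonnet formula forces
\begin{equation}\label{GB}
\sum_j a_{ij}\rho_j+|\theta_i|=2\qquad(i\in I),
\end{equation}
which we assume throughout. If all $\eta_i$ vanish and $\omega_i=e^{u_i}dx\,dy/4\pi$, then \eqref{LS} takes the familiar form
\[
\Delta u_i+\sum_j a_{ij}e^{u_j}=-4\pi\sum_{p\in\mathbb{C}}\beta_i(p)\delta_p\quad\text{in }\mathbb{R}^2,
\]
with $u_i=-(4-2\beta_i(\infty))\log|z|+O(1)$ at infinity. We denote by $Z$ the union of the supports of the $\theta_i$.

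The problem we consider is whether the Troyanov-Luo-Tian theorem holds for \eqref{LS}. Chanillo and Kiessling \cite{CK} treated the case $Z=\varnothing$. Rotationally symmetric solutions, which have at most two cone points, are classified in \cite{CSW,LZ1,PT} by moving planes and ordinary differential equations. With more cone points, sufficient conditions for existence come from Moser-Trudinger inequalities \cite{SW,Bat} and from degree theory \cite{LZ2,GZ}, under further assumptions on $A$ or on the cone points. For certain $2\times2$ systems in plane domains, \cite{GJM} obtains uniqueness by showing that the two components coincide. The analogous problem for Toda systems, where the off-diagonal entries are negative, is studied in \cite{LNW,HLW}. To our knowledge, neither uniqueness nor a necessary and sufficient condition for existence was known for \eqref{LS} with three or more cone points, apart from cases that reduce to a single equation.

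Our method comes from the recent paper of Futaki and Shi \cite{FS} on the coupled cscK equation of Datar-Pingali \cite{DP}. They express the coupled K-energy through the ordinary K-energy and mixed Deligne pairings, and deduce that it is convex when every potential follows its own geodesic. We find that the free energy $\M$ of a Liouville system (Definition \ref{def:M}) has the same structure. Let $\omega$ be the round form of area $1$ and write $\omega_i=\rho_i(\omega+dd^c\varphi_i)$. Then
\begin{equation}\label{CT}
\M=\sum_i\rho_i\,\M_{\theta_i}(\varphi_i)+\frac14\sum_{i,j}a_{ij}\rho_i\rho_j\Bigl(2\pair{\varphi_i}{\varphi_j}-\pair{\varphi_i}{\varphi_i}-\pair{\varphi_j}{\varphi_j}\Bigr),
\end{equation}
where $\M_{\theta_i}$ is the K-energy twisted by $\theta_i$ and $\pair{\cdot}{\cdot}$ is the Deligne pairing. This formula leads to the following results.

\begin{theorem}\label{thm:convex}
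The functional $\M$ is convex along any tuple of weak geodesics joining two tuples of finite entropy. The solutions of \eqref{LS} are exactly the minimizers of $\M$.
\end{theorem}

\begin{theorem}\label{thm:unique}
Any two solutions of \eqref{LS} differ by a M\"obius transformation that fixes $Z$ pointwise. If $Z$ has at least three points, then there is at most one solution, and it is non-degenerate: the linearized system
\begin{equation}\label{lin}
dd^cf_i+\sum_j a_{ij}f_j\,\omega_j=0,\qquad\int_Xf_i\,\omega_i=0\qquad(i\in I)
\end{equation}
has no nonzero bounded real solution.
\end{theorem}

Existence is decided by the slopes of $\M$ along families in which some of the metrics concentrate at one point.

\begin{definition}\label{def:stable}
For $\varnothing\neq J\subset I$ and $p\in X$, put
\[
\Lambda(J,p):=2\sum_{i\in J}\rho_i\bigl(1-\beta_i(p)\bigr)-\sum_{i,j\in J}a_{ij}\rho_i\rho_j .
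\]
We call the data $(A,\rho,\theta)$ \emph{stable} if $\Lambda(J,p)>0$ for all $J$ and $p$.
\end{definition}

These are finitely many inequalities in the numbers $a_{ij},\rho_i,\beta_i(p)$, of the type introduced in \cite{CSW,Bat}. By \eqref{GB},
\begin{equation}\label{cut}
\Lambda(J,p)=\sum_{i\in J}\rho_i\Bigl(\theta_i(X\setminus\{p\})-\beta_i(p)\Bigr)+\sum_{i\in J,\ j\notin J}a_{ij}\rho_i\rho_j ,
\end{equation}
so for $N=1$ stability is Troyanov's condition.

\begin{theorem}\label{thm:exist}\mbox{}\\
$(\mathrm{i})$ If $Z$ has at least three points, then \eqref{LS} has a solution if and only if the data are stable.\\
$(\mathrm{ii})$ If $Z$ consists of two points $p,q$, then \eqref{LS} has a solution if and only if $\Lambda(I,p)=0$ and $\Lambda(J,p)>0$ for all $\varnothing\neq J\subsetneq I$.\\
$(\mathrm{iii})$ If $Z$ is one point, there is no solution. If $Z$ is empty, the solutions are $\omega_i=\rho_i\,\sigma^*\omega$ with $\sigma$ a M\"obius transformation.
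\end{theorem}

Parts (ii) and (iii) are essentially contained in \cite{CK,CSW,PT}, and we prove them for completeness. The sufficiency in (i) is known for positive definite $A$ \cite{Bat} and in the absence of cone points \cite{SW}. The main new statements are Theorems \ref{thm:convex} and \ref{thm:unique} and the necessity in (i).

Finally, consider on the unit sphere $S^2$ the mean field system
\begin{equation}\label{MF}
\Delta u_i+\sum_j a_{ij}\varrho_j\left(\frac{h_je^{u_j}}{\int_{S^2}h_je^{u_j}}-\frac1{4\pi}\right)=0,\qquad\int_{S^2}u_i=0,
\end{equation}
with masses $\varrho_j>0$ and smooth weights $h_j>0$. The next corollary extends to systems the theorem of Lin \cite{Lin} for one equation with $h=1$ and mass less than $8\pi$.

\begin{corollary}\label{cor:MF}
Suppose that $\Delta\log h_i\leq 2-\frac1{4\pi}\sum_ja_{ij}\varrho_j$ for all $i$, with strict inequality for some $i$ at some point. Then \eqref{MF} has exactly one solution. In particular, if all $h_i=1$ and $\sum_ja_{ij}\varrho_j\leq8\pi$ for all $i$, with strict inequality for some $i$, then $u=0$ is the only solution.
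\end{corollary}

The constant $8\pi$ cannot be raised, even for a single index $i$ (Example \ref{ex:sharp}). We make no claim about cone angles larger than $2\pi$ or about negative couplings; see Remark \ref{rem:limits}.

\paragraph{Organization of the paper} Section \ref{sec:2} collects the facts we need about entropy and weak geodesics, and puts \eqref{LS} in mean field form. In Section \ref{sec:3} we prove \eqref{CT} and Theorem \ref{thm:convex}, and relate the numbers $\Lambda(J,p)$ to the growth of $\M$. In Section \ref{sec:4} we identify solutions of the linearized system with holomorphic vector fields, and deduce Theorems \ref{thm:unique} and \ref{thm:exist} and Corollary \ref{cor:MF}.

\paragraph{Disclosure on the use of AI} This paper was written by an AI system.

\section{Background}\label{sec:2}

\subsection{Potentials and entropy}
In a holomorphic coordinate $z$ put $d\lambda=\frac{\sqrt{-1}}{2\pi}dz\wedge d\bar z$, so that $dd^cu=u_{z\bar z}\,d\lambda$. The Ricci current of $e^{-w}d\lambda$ is $dd^cw$. The round form is $\omega=(1+|z|^2)^{-2}d\lambda$, and $\Ric(\omega)=2\omega$. Let
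\[
g(x,y):=\log\|x-y\|^2\leq0,\qquad \|x-y\|^2:=\frac{|x-y|^2}{(1+|x|^2)(1+|y|^2)},
\]
and let $B(x,r)$ be the disc for the chordal distance $\|x-y\|$. The potential of a probability measure $\mu$ is
\[
\varphi_\mu:=\int_Xg(\cdot,y)\,d\mu(y),\qquad\omega+dd^c\varphi_\mu=\mu,\qquad\int_X\varphi_\mu\,\omega=-1 .
\]
For every $q>1$, integration against $g$ is a compact operator $L^q(\omega)\to C^0(X)$.

For differences of bounded $\omega$-subharmonic functions, the Dirichlet form
\[
D(\varphi,\psi):=-\int_X\varphi\,dd^c\psi
\]
is symmetric and nonnegative, and $D(\varphi):=D(\varphi,\varphi)$ vanishes only on constants. If $\mu$ and $\mu'$ have bounded potentials, then
\begin{equation}\label{Dg}
D(\varphi_\mu,\varphi_{\mu'})=-1-\iint g\,d\mu\,d\mu' .
\end{equation}

For $\theta_i$ as in \eqref{theta}, let $\nu_i$ be the probability measure proportional to $e^{-\tau_i}\omega$, where $\tau_i=\int g(\cdot,y)\,d\theta_i(y)$. Then
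\begin{equation}\label{nu}
\Ric(\nu_i)=(2-|\theta_i|)\,\omega+\theta_i,\qquad\nu_i\asymp\prod_p\|\cdot-p\|^{-2\beta_i(p)}\,\omega ,
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants. The density of $\nu_i$ is in $L^q(\omega)$ for some $q>1$.

The relative entropy $\Ent(\mu,\nu)=\int\log(d\mu/d\nu)\,d\mu\in[0,\infty]$ is convex and weakly lower semicontinuous in $\mu$. It satisfies the inequalities of Gibbs and Pinsker,
\begin{equation}\label{GP}
\int u\,d\mu\leq\Ent(\mu,\nu)+\log\int e^u\,d\nu,\qquad\Ent(\mu,\nu)\geq\tfrac12\|\mu-\nu\|_1^2,
\end{equation}
where $\|\cdot\|_1$ is the total variation norm. Fix $\varepsilon_0>0$ so small that the functions $e^{-\varepsilon_0g(x,\cdot)}$, $x\in X$, are bounded in $L^2(\nu_i)$ for all $i$. Taking $u=-\varepsilon_0g(x,\cdot)$ in \eqref{GP} gives
\begin{equation}\label{bdd}
0\leq-\varphi_\mu\leq C\bigl(\Ent(\mu,\nu_i)+1\bigr).
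\end{equation}
So measures of finite entropy have bounded potentials.

\begin{lemma}\label{lem:cont}
The function $(\mu,\mu')\mapsto\iint g\,d\mu\,d\mu'$ is weakly continuous on every set of the form $\{\Ent(\mu,\nu_i)\leq C,\ \Ent(\mu',\nu_j)\leq C\}$.
\end{lemma}
\begin{proof}
Since $\max(g,\log r^2)$ is continuous, it is enough to show that the integral of $-g$ over $\{\|x-y\|<r\}$ tends to $0$ uniformly as $r\to0$. Write $\mu'=F\nu_j$. By the inequality $aF\leq F\log^+F+e^a$, that integral is at most
\[
\frac1{\varepsilon_0}\left(\sup_y\mu(B(y,r))\int F\log^+F\,d\nu_j+\sup_x\int_{B(x,r)}e^{-\varepsilon_0g(x,\cdot)}d\nu_j\right).
\]
The second term tends to $0$ by the choice of $\varepsilon_0$. So does the first, because $\int F\log^+F\,d\nu_j\leq C+1$ and $\mu(B(y,r))\log r^{-2}\leq-\varphi_\mu(y)$ is bounded by \eqref{bdd}.
\end{proof}

\subsection{Weak geodesics and the twisted K-energy}
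In dimension one, the Deligne pairing \cite{SD,FS} and the Monge-Amp\`ere energy of bounded $\omega$-subharmonic functions are
\begin{equation}\label{Del}
\pair{\varphi}{\psi}:=\int_X\varphi\,\omega+\int_X\psi\,\omega-D(\varphi,\psi),\qquad E(\varphi):=\tfrac12\pair{\varphi}{\varphi}.
\end{equation}
A path $(\varphi^t)_{0<t<1}$ is a \emph{subgeodesic} if $(x,s)\mapsto\varphi^{\operatorname{Re}s}(x)$ is $\operatorname{pr}_1^*\omega$-plurisubharmonic on $X\times\{0<\operatorname{Re}s<1\}$. The average of two subgeodesics is a subgeodesic. The \emph{weak geodesic} from $\varphi^0$ to $\varphi^1$ is the upper envelope of the subgeodesics whose boundary values are at most $\varphi^0$ and $\varphi^1$.

\begin{theorem}[{\cite[Section 2.2]{Bern}, \cite[Section 6]{BBGZ}}]\label{thm:geod}
Let $\varphi^0,\varphi^1$ be bounded $\omega$-subharmonic functions. The weak geodesic $(\varphi^t)$ is a subgeodesic with these endpoints, and
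\[
\sup_X|\varphi^t-\varphi^s|\leq|t-s|\,\sup_X|\varphi^1-\varphi^0|.
\]
The energy $E$ is affine along $(\varphi^t)$ and convex along every bounded subgeodesic.
\end{theorem}

The Chen-Tian formula for the K-energy twisted by $\theta_i$ reads
\begin{equation}\label{Mtheta}
\M_{\theta_i}(\varphi):=\Ent(\omega+dd^c\varphi,\nu_i)-\tfrac12(2-|\theta_i|)\,D(\varphi).
\end{equation}
The next result is the convexity theorem of Berman-Berndtsson \cite{BB}, as extended by Berman-Darvas-Lu to twisting forms $\chi+dd^c\tau\geq0$ with $\chi\geq0$ smooth and $e^{-\tau}$ integrable. In our case $\theta_i=|\theta_i|\omega+dd^c\tau_i$.

\begin{theorem}[{\cite[Theorem 1.2]{BDL}}]\label{thm:BDL}
For $\theta_i$ as in \eqref{theta} and every weak geodesic $(\varphi^t)$ with bounded endpoints, the function $t\mapsto\M_{\theta_i}(\varphi^t)\in\mathbb{R}\cup\{\infty\}$ is convex on $[0,1]$.
\end{theorem}

\subsection{Liouville systems in mean field form}
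From now on we write
\[
\mu_i:=\omega_i/\rho_i,\qquad\varphi_i:=\varphi_{\mu_i},\qquad b_{ij}:=a_{ij}\rho_j,\qquad c_{ij}:=a_{ij}\rho_i\rho_j=c_{ji},
\]
and we let $S$ be the finite set of points at which some $\beta_i$ is positive. By a solution of \eqref{LS} we mean a tuple of measures, locally of the form $e^{-w_i}d\lambda$ with $w_i\in L^1_{\rm loc}$, that satisfies \eqref{LS} in the sense of distributions. We also call $\mu=(\mu_i)$ a solution.

\begin{lemma}\label{lem:MF}
A tuple $\mu$ is a solution if and only if the $\varphi_i$ are bounded and
\begin{equation}\label{fix}
\mu_i=G_i(\varphi):=\frac{e^{-\sum_jb_{ij}\varphi_j}\,\nu_i}{\int_Xe^{-\sum_jb_{ij}\varphi_j}\,d\nu_i}\qquad(i\in I).
\end{equation}
In that case $\mu_i\asymp\nu_i$, and $\varphi_i$ is continuous on $X$ and smooth on $X\setminus S$.
\end{lemma}
\begin{proof}
By \eqref{GB} and \eqref{nu}, the system says that $\log(d\mu_i/d\nu_i)+\sum_jb_{ij}\varphi_j$ is harmonic on $X$, hence constant. This is \eqref{fix}. The $\mu_j$ have no atoms, so $e^{-\varphi_j}$ lies in every $L^q$ with $q<\infty$ \cite{BM}. By H\"older's inequality the density of $\mu_i$ is in $L^q$ for some $q>1$, so $\varphi_i$ is continuous. Smoothness off $S$ follows from elliptic regularity.
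\end{proof}

\section{The K-energy of a Liouville system}\label{sec:3}

\subsection{A Chen-Tian formula and convexity}
We say that a tuple $\mu$ of probability measures has \emph{finite entropy} if
\[
H(\mu):=\sum_i\rho_i\Ent(\mu_i,\nu_i)<\infty .
\]
\begin{definition}\label{def:M}
The K-energy of \eqref{LS} is the following functional on tuples of finite entropy:
\[
\M(\mu):=H(\mu)-\frac12\sum_{i,j}c_{ij}D(\varphi_i,\varphi_j).
\]
\end{definition}
By \eqref{Dg}, it is the usual free energy of \cite{CSW,SW} up to a constant:
\begin{equation}\label{HQ}
\M=H-Q+\text{const},\qquad Q(\mu):=-\frac12\sum_{i,j}c_{ij}\iint g\,d\mu_i\,d\mu_j\geq0 .
\end{equation}

\begin{proposition}\label{prop:CT}
We have
\begin{equation}\label{CT2}
\M(\mu)=\sum_i\rho_i\M_{\theta_i}(\varphi_i)+\frac14\sum_{i,j}c_{ij}D(\varphi_i-\varphi_j),
\end{equation}
and this is the formula \eqref{CT}.
\end{proposition}
\begin{proof}
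By \eqref{GB}, $\sum_jc_{ij}=\rho_i(2-|\theta_i|)$. Since $c_{ij}$ is symmetric,
\[
\frac14\sum_{i,j}c_{ij}D(\varphi_i-\varphi_j)=\frac12\sum_i\rho_i(2-|\theta_i|)D(\varphi_i)-\frac12\sum_{i,j}c_{ij}D(\varphi_i,\varphi_j).
\]
With \eqref{Mtheta} this gives \eqref{CT2}. By \eqref{Del}, $D(\varphi-\psi)=2\pair{\varphi}{\psi}-\pair{\varphi}{\varphi}-\pair{\psi}{\psi}$, which gives \eqref{CT}.
\end{proof}

The next lemma is the one-dimensional case of the convexity of mixed pairings in \cite[Section 3.2]{FS}. We recall the polarization argument given there.

\begin{lemma}\label{lem:joint}
If $(\varphi^t)$ and $(\psi^t)$ are weak geodesics with bounded endpoints, then $t\mapsto D(\varphi^t-\psi^t)$ is convex on $[0,1]$.
\end{lemma}
\begin{proof}
Bilinearity gives $\pair{\varphi}{\psi}=4E(\frac{\varphi+\psi}2)-E(\varphi)-E(\psi)$, and therefore
\[
D(\varphi^t-\psi^t)=8E\Bigl(\frac{\varphi^t+\psi^t}{2}\Bigr)-4E(\varphi^t)-4E(\psi^t).
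\]
By Theorem \ref{thm:geod}, the first term is convex and the other two are affine. All three are continuous on $[0,1]$, since $E$ is Lipschitz for the uniform norm.
\end{proof}

\subsection{Relation with entropy}
As in \cite[Theorem 3]{FS}, the K-energy is tied to the equation through a relative entropy.

\begin{lemma}\label{lem:expand}
Let $\mu,\mu'$ have finite entropy, and put $\psi_i=\varphi_{\mu_i'}-\varphi_i$. Then
\begin{equation}\label{expand}
\M(\mu')-\M(\mu)=\sum_i\rho_i\Bigl(\Ent(\mu_i',G_i(\varphi))-\Ent(\mu_i,G_i(\varphi))\Bigr)-\frac12\sum_{i,j}c_{ij}D(\psi_i,\psi_j).
\end{equation}
\end{lemma}
\begin{proof}
Since $\log(dG_i(\varphi)/d\nu_i)=-\sum_jb_{ij}\varphi_j+\text{const}$ and $\mu_i'-\mu_i=dd^c\psi_i$, we have
\[
H(\mu')-H(\mu)=\sum_i\rho_i\Bigl(\Ent(\mu_i',G_i(\varphi))-\Ent(\mu_i,G_i(\varphi))\Bigr)+\sum_{i,j}c_{ij}D(\varphi_j,\psi_i).
\]
The last sum cancels the cross terms in $-\frac12\sum c_{ij}D(\varphi_i+\psi_i,\varphi_j+\psi_j)$.
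\end{proof}

\begin{lemma}\label{lem:EL}
A minimizer of $\M$ is a solution. If all $\theta_i$ are rotation invariant, the same holds for a minimizer among rotation invariant tuples.
\end{lemma}
\begin{proof}
Let $\mu$ be the minimizer, and apply \eqref{expand} with $\mu_i'=(1-s)\mu_i+sG_i(\varphi)$. In the second case this tuple is again invariant. By convexity of the entropy,
\[
0\leq\M(\mu')-\M(\mu)\leq-s\sum_i\rho_i\Ent(\mu_i,G_i(\varphi))+O(s^2).
\]
Letting $s\to0^+$ gives $\mu_i=G_i(\varphi)$, and Lemma \ref{lem:MF} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $\mu^0,\mu^1$ have finite entropy. Their potentials are bounded by \eqref{bdd}. For each $i$, let $(\varphi_i^t)$ be the weak geodesic joining the $i$-th potentials, and put $\mu_i^t=\omega+dd^c\varphi_i^t$. By Theorem \ref{thm:BDL} and Lemma \ref{lem:joint}, every term of \eqref{CT2} is finite and convex in $t$. Hence so is $\M(\mu^t)$.

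Minimizers are solutions by Lemma \ref{lem:EL}. Conversely, let $\mu^0$ be a solution. It has finite entropy because $\mu_i^0\asymp\nu_i$. Put $\psi_i=\varphi_i^t-\varphi_i^0$ and $x_j=\|\mu_j^t-\mu_j^0\|_1$. Theorem \ref{thm:geod} gives $|\psi_i|\leq Ct$, so
\[
|D(\psi_i,\psi_j)|=\Bigl|\int_X\psi_i\,d(\mu_j^t-\mu_j^0)\Bigr|\leq Ct\,x_j .
\]
The form $D$ ignores additive constants, and $G_i(\varphi^0)=\mu_i^0$. So \eqref{expand} and Pinsker's inequality yield
\[
\M(\mu^t)-\M(\mu^0)\geq\sum_j\Bigl(\frac{\rho_j}2x_j^2-C't\,x_j\Bigr)\geq-C''t^2 .
\]
By convexity, $\M(\mu^1)-\M(\mu^0)\geq t^{-1}(\M(\mu^t)-\M(\mu^0))\geq-C''t$. Letting $t\to0$ shows that $\mu^0$ is a minimizer.
\end{proof}

\subsection{Asymptotic slopes and coercivity}
\begin{proposition}\label{prop:semi}
If \eqref{LS} has a solution, then $\Lambda(J,p)\geq0$ for all $J$ and $p$.
\end{proposition}
\begin{proof}
For $i\in J$ let $\mu_i$ be the normalized restriction of $\nu_i$ to $B(p,r)$, and for $i\notin J$ let $\mu_i=\nu_i$. By \eqref{nu},
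\[
\Ent(\mu_i,\nu_i)=-\log\nu_i(B(p,r))=(1-\beta_i(p))\log r^{-2}+O(1)\qquad(i\in J).
\]
We have $g\leq\log(4r^2)$ on $B(p,r)\times B(p,r)$, and $g\leq0$ everywhere. Hence \eqref{HQ} gives
\[
\M(\mu)\leq\tfrac12\Lambda(J,p)\log r^{-2}+O(1)\qquad(r\to0).
\]
By Theorem \ref{thm:convex}, $\M$ is bounded below, and the claim follows.
\end{proof}

In the other direction we need a logarithmic Hardy-Littlewood-Sobolev inequality with conical weights, for a matrix that need not be definite. We prove it by localization and rearrangement, in the spirit of \cite{SW}. For $m\in[0,1]^N$ put
\begin{equation}\label{Phi}
\Phi_p(m):=\sum_i\rho_i(1-\beta_i(p))\,m_i-\frac12\sum_{i,j}c_{ij}m_im_j .
\end{equation}
At the vertex $\mathbf 1_J$ of the cube its value is $\frac12\Lambda(J,p)$. Since $c_{ii}\geq0$, it is concave in each variable separately.

\begin{proposition}\label{prop:coercive}
If the data are stable, then $\M\geq\varepsilon H-C$ for some $\varepsilon,C>0$, and \eqref{LS} has a solution. This statement does not require $\eta_i\geq0$.
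\end{proposition}
\begin{proof}
Only finitely many polynomials $\Phi_p$ occur. By stability there is $\kappa_0>1$ such that, for all $p$,
\begin{equation}\label{cube}
\sum_i\rho_i(1-\beta_i(p))\,m_i\geq\frac{\kappa_0}2\sum_{i,j}c_{ij}m_im_j
\end{equation}
at every vertex of the cube. Separate concavity extends \eqref{cube} to all $m\in[0,1]^N$. Fix $1<\kappa<\kappa_0$.

\emph{Step 1: a local inequality.} Fix $p$ and write $\beta_i=\beta_i(p)$. Let $\sigma_i=f_i\,d\lambda$ be positive measures of mass at most $1$ on the unit disc, with $f_i\log f_i$ integrable. We claim that
\begin{equation}\label{local}
\sum_i\rho_i\int\log\bigl(f_i|z|^{2\beta_i}\bigr)\,d\sigma_i\geq-\frac\kappa2\sum_{i,j}c_{ij}\iint\log|x-y|^2\,d\sigma_i\,d\sigma_j-C .
\end{equation}
Replace each $f_i$ by its symmetric decreasing rearrangement. This preserves $\int f_i\log f_i\,d\lambda$ and does not increase $\int\log|z|^{2\beta_i}\,d\sigma_i$. By Riesz's inequality for the kernel $\log^+(4/|x-y|^2)$, it does not decrease the right-hand side \cite[Theorems 3.4 and 3.7]{LL}. So we may assume that the $f_i$ are radial.

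Put $t=-\log|z|^2$, and let $m_i(s)\in[0,1]$ be the $\sigma_i$-measure of $\{t>s\}$. The mean of $-\log|x-y|^2$ over a pair of concentric circles is $\min(t(x),t(y))$. Hence
\[
-\iint\log|x-y|^2\,d\sigma_i\,d\sigma_j=\int_0^\infty m_im_j\,ds .
\]
Next apply $F\log F\geq uF-e^{u}$ with $F=f_i|z|^{2\beta_i}$ and $u=\frac{\kappa}{\kappa_0}(1-\beta_i)t$, and integrate against $|z|^{-2\beta_i}d\lambda$. The image of this measure under $t$ is $e^{-(1-\beta_i)t}dt$, so $e^u$ is integrable, and
\[
\int\log\bigl(f_i|z|^{2\beta_i}\bigr)\,d\sigma_i\geq\frac\kappa{\kappa_0}(1-\beta_i)\int_0^\infty m_i\,ds-C .
\]
Now \eqref{local} follows by integrating \eqref{cube} in $s$.

\emph{Step 2: localization.} Add a point to $S$ if it is empty. Fix an integer $K$ and small radii $0<r_0<\dots<r_K$ such that the closed discs of radius $r_K$ about the points of $S$ are disjoint. Given $\mu$, there is $\ell\in\{1,\dots,K\}$ for which the union of rings
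\[
R=\bigcup_{p\in S}\bigl(B(p,r_\ell)\setminus B(p,r_{\ell-1})\bigr)
\]
satisfies $\sum_i\mu_i(R)\leq N/K$. The set $X\setminus R$ consists of the discs $B(p,r_{\ell-1})$ and one outer piece. These pieces lie at a positive distance from each other. We split the double integral defining $Q$ into three parts.

Pairs $(x,y)$ with a point in $R$ contribute at most $C_0K^{-1}(H+1)$ by \eqref{bdd}, where $C_0$ does not depend on $K$. Pairs in two different pieces contribute at most a constant $C_K$.

Finally, each piece $U$ lies in the unit disc of an affine coordinate $z$ on $X$ such that $\nu_i\asymp|z|^{-2\beta_i(p)}d\lambda$ on $U$. Here $p$ is the centre of $U$ if $U$ is one of the discs, and $p$ is any point outside $S$ if $U$ is the outer piece. On $U\times U$ the difference $g-\log|x-y|^2$ is bounded. Write $\mu_i=F_i\nu_i$. By \eqref{local}, the pairs in $U\times U$ contribute at most
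\[
\kappa^{-1}\sum_i\rho_i\int_UF_i\log F_i\,d\nu_i+C_K .
\]
We sum over the pieces and use $F_i\log F_i\geq-1$ on $R$. The result is
\[
Q\leq(\kappa^{-1}+C_0K^{-1})H+C_K' .
\]
For large $K$ the coefficient of $H$ is less than $1$, so $\M\geq\varepsilon H-C$.

\emph{Step 3: a minimizer.} A minimizing sequence has bounded entropy. By Lemma \ref{lem:cont} and lower semicontinuity of $H$, any weak limit point minimizes $\M$. It is a solution by Lemma \ref{lem:EL}. Neither this proof nor those lemmas use the sign of $\eta_i$.
\end{proof}

\section{Uniqueness and existence}\label{sec:4}

\subsection{Holomorphic vector fields}
The following Bochner-type computation is the infinitesimal counterpart of Theorem \ref{thm:convex}.

\begin{proposition}\label{prop:bochner}
Let $\mu_i=e^{-w_i}d\lambda$ be a solution, and let $(f_i)$ be a bounded real solution of \eqref{lin}. Then there is a holomorphic vector field $V\partial_z$ on $X$, vanishing on $Z$, such that
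\begin{equation}\label{div}
f_ie^{-w_i}=\partial_z\bigl(Ve^{-w_i}\bigr)\quad\text{on }X\setminus S,\text{ for all }i\in I .
\end{equation}
In particular, $f=0$ if $Z$ has at least three points.
\end{proposition}
\begin{proof}
Put $\psi_i=\int g(\cdot,y)f_i(y)\,d\mu_i(y)$, so that $dd^c\psi_i=f_i\mu_i$. By \eqref{lin}, the function $f_i+\sum_jb_{ij}\psi_j$ is constant. All these functions are smooth on $X\setminus S$. There
\[
V_i:=e^{w_i}\,\partial_{\bar z}\psi_i
\]
defines a vector field $V_i\partial_z$ that does not depend on the coordinate. Its squared length for the metric $\mu_i$ is $|V_i|^2e^{-w_i}$.

We first check that this length is bounded. Centre the coordinate at $p\in S$ and write $\beta=\beta_i(p)$, so that $e^{-w_i}\asymp|z|^{-2\beta}$. For small $z$,
\[
|\partial_{\bar z}\psi_i|\leq C+C\int_{|\zeta|<1}\frac{|\zeta|^{-2\beta}}{|z-\zeta|}\,d\lambda(\zeta)\leq C'|z|^{-\beta},
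\]
because the integral is $O(1)$, $O(\log|z|^{-1})$ or $O(|z|^{1-2\beta})$ according as $\beta<\frac12$, $\beta=\frac12$ or $\beta>\frac12$. Therefore
\begin{equation}\label{Vbound}
|V_i|^2e^{-w_i}\leq C\quad\text{on }X\setminus S,\qquad|V_i|\leq C|z|^{\beta_i(p)}\quad\text{near }p\in S .
\end{equation}

The equation $dd^c\psi_i=f_i\mu_i$ says that $\partial_z(V_ie^{-w_i})=f_ie^{-w_i}$, that is,
\[
\partial_zV_i-(\partial_zw_i)V_i=f_i .
\]
We apply $\partial_{\bar z}$ to this identity. Writing $\eta_i=\hat\eta_i\,d\lambda$, we have
\[
\partial_z\partial_{\bar z}w_i=\hat\eta_i+\sum_jb_{ij}e^{-w_j},\qquad\partial_{\bar z}f_i=-\sum_jb_{ij}e^{-w_j}V_j .
\]
It follows that
\begin{equation}\label{Boch}
e^{w_i}\,\partial_z\bigl(e^{-w_i}\partial_{\bar z}V_i\bigr)=\hat\eta_iV_i+\sum_jb_{ij}e^{-w_j}(V_i-V_j).
\end{equation}
Let $\chi$ be a real smooth function with compact support in $X\setminus S$. Multiply \eqref{Boch} by $\rho_i\chi^2\bar V_ie^{-w_i}d\lambda$, integrate by parts and sum over $i$. Using $c_{ij}=c_{ji}$ we obtain
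\begin{align*}
&\sum_i\rho_i\int\chi^2|\partial_{\bar z}V_i|^2\,d\mu_i+\sum_i\rho_i\int\chi^2|V_i|^2e^{-w_i}\eta_i
+\frac12\sum_{i,j}c_{ij}\int\chi^2|V_i-V_j|^2e^{-w_i-w_j}d\lambda\\
&\qquad=-2\sum_i\rho_i\int\chi\,(\partial_z\chi)\,\bar V_i\,(\partial_{\bar z}V_i)\,e^{-w_i}d\lambda\\
&\qquad\leq\frac12\sum_i\rho_i\int\chi^2|\partial_{\bar z}V_i|^2\,d\mu_i+C\int|\partial_z\chi|^2d\lambda ,
\end{align*}
where the last step uses \eqref{Vbound}. All integrands are globally defined. Since $S$ is finite, there are logarithmic cutoff functions $\chi$ that tend to $1$ on $X\setminus S$ and whose Dirichlet integrals tend to $0$. By Fatou's lemma, each $V_i$ is holomorphic on $X\setminus S$ and vanishes where $\eta_i>0$, and $V_i=V_j$ whenever $a_{ij}>0$.

Since $A$ is irreducible, all the $V_i$ equal one field $V$, and \eqref{div} holds. By \eqref{Vbound}, $V$ extends holomorphically across $S$ and vanishes there. Thus $V$ vanishes on $Z$. A nonzero holomorphic vector field on $\PP^1$ has at most two zeros, which gives the last assertion.
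\end{proof}

\subsection{Uniqueness}
When $Z$ consists of two points, we place them at $0$ and $\infty$. Then all $\eta_i$ vanish, and the maps $z\mapsto az$, $a\in\mathbb{C}^*$, take solutions to solutions. In this case we call a solution \emph{normalized} if $\int\log|z|^2\,d\mu_1=0$. Every solution is normalized by a unique dilation with $a>0$. When $Z$ has at least three points, we call every solution normalized.

\begin{lemma}\label{lem:isolated}
If $Z$ has at least two points, then the normalized solutions form a discrete set for the uniform topology on their potentials.
\end{lemma}
\begin{proof}
Suppose that $\mu^k$ and $\mu$ are normalized solutions with $0<\varepsilon_k:=\max_i\sup_X|\varphi_i^k-\varphi_i|\to0$. Put $\psi^k=(\varphi^k-\varphi)/\varepsilon_k$, and write $\mu_i^k-\mu_i=\varepsilon_kf_i^k\mu_i$. By \eqref{fix},
\[
f_i^k=-\sum_jb_{ij}\Bigl(\psi_j^k-\int\psi_j^k\,d\mu_i\Bigr)+O(\varepsilon_k)\quad\text{uniformly},\qquad\psi_i^k=\int g(\cdot,y)f_i^k(y)\,d\mu_i(y).
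\]
The densities of the measures $f_i^k\mu_i$ are bounded in $L^q$ for some $q>1$. So along a subsequence $\psi^k\to\psi$ and $f^k\to f$ uniformly. The limit $f$ solves \eqref{lin}. It is nonzero, because $\psi_i=\int gf_i\,d\mu_i$ and $\psi$ has norm $1$.

If $Z$ has at least three points, this contradicts Proposition \ref{prop:bochner}. If $Z=\{0,\infty\}$, then \eqref{div} holds with $V=cz$ for some $c\in\mathbb{C}$, and the normalization gives
\[
0=\int\log|z|^2\,f_1\,d\mu_1=\int\log|z|^2\,\partial_z\bigl(cze^{-w_1}\bigr)\,d\lambda=-c .
\]
There are no boundary terms, since $\beta_1(0),\beta_1(\infty)<1$. Hence $f=0$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique} and of Theorem \ref{thm:exist} $(\mathrm{iii})$]
Suppose first that $Z$ has at least two points, and let $\mu^0,\mu^1$ be solutions. Join them by a tuple of weak geodesics $(\mu^t)$. By Theorem \ref{thm:convex}, both endpoints minimize $\M$ and $\M(\mu^t)$ is convex. So every $\mu^t$ is a minimizer, and hence a solution.

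By Theorem \ref{thm:geod}, the potentials of $\mu^t$ depend continuously on $t$ in the uniform topology. By \eqref{fix}, the densities are then continuous in $L^q$. If $Z=\{0,\infty\}$, it follows that the dilation normalizing $\mu^t$ is continuous in $t$. In all cases we obtain a continuous path of normalized solutions, which is constant by Lemma \ref{lem:isolated}. Thus $\mu^0=\mu^1$ if $Z$ has at least three points, and $\mu^0,\mu^1$ differ by a dilation if $Z=\{0,\infty\}$. Non-degeneracy is part of Proposition \ref{prop:bochner}.

If $Z=\{p\}$, then $\Lambda(I,p)=-\sum_i\rho_i\beta_i(p)<0$ by \eqref{cut}. There is no solution, by Proposition \ref{prop:semi}.

Finally, let $Z=\varnothing$. Theorem \ref{thm:convex} for the single equation $\Ric(\mu)=2\mu$ shows that the untwisted K-energy $\M_0$ is nonnegative. The round tuple has $\M=0$, so any solution has $\M\leq0$. By \eqref{CT2}, $D(\varphi_i-\varphi_j)=0$ whenever $a_{ij}>0$. Hence all the $\mu_i$ are equal to one smooth form with $\Ric(\mu)=2\mu$. Such a form is $\sigma^*\omega$ for a M\"obius transformation $\sigma$. Conversely, these tuples are solutions.
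\end{proof}

\subsection{The case of at least three points}
\begin{proof}[Proof of Theorem \ref{thm:exist} $(\mathrm{i})$]
Stability implies existence by Proposition \ref{prop:coercive}. Conversely, suppose that a solution $\mu$ exists, and fix $J$ and $p$. For small $\varepsilon\geq0$ define new data, with the same areas $\rho_i$, by
\[
\theta_i^\varepsilon=\beta_i(p)\delta_p+(1-\varepsilon)\,\theta_i|_{X\setminus\{p\}},\qquad a_{ij}^\varepsilon=(1-\varepsilon)a_{ij}\quad(i\neq j),
\]
and let $a_{ii}^\varepsilon\geq a_{ii}$ be determined by \eqref{GB}. These data satisfy all our standing assumptions. By \eqref{cut},
\begin{equation}\label{pert}
\Lambda^\varepsilon(J,p)=\Lambda(J,p)-\varepsilon\Bigl(\sum_{i\in J}\rho_i\,\theta_i(X\setminus\{p\})+\sum_{i\in J,\ j\notin J}c_{ij}\Bigr).
\end{equation}
The bracket is positive. For $J\neq I$ this follows from irreducibility, and for $J=I$ from $Z\not\subset\{p\}$.

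Let $G_i^\varepsilon$ be the map in \eqref{fix} for the new data, and define
\[
T^\varepsilon:C^0(X)^N\to C^0(X)^N,\qquad T^\varepsilon(\phi)_i=\phi_i-\int g(\cdot,y)\,dG_i^\varepsilon(\phi)(y).
\]
Zeros of $T^\varepsilon$ are potentials of solutions for the new data. By dominated convergence, the density of $\nu_i^\varepsilon$ depends continuously on $\varepsilon$ in $L^q$ for some $q>1$. So $T^\varepsilon$ is $C^1$ in $\phi$, and both $T^\varepsilon$ and its derivative are continuous in $(\varepsilon,\phi)$.

We have $T^0(\varphi)=0$, and the derivative of $T^0$ at $\varphi$ is the identity plus a compact operator. If $\psi$ is in its kernel, then $\psi_i=\int gf_i\,d\mu_i$ with $f_i=-\sum_jb_{ij}(\psi_j-\int\psi_j\,d\mu_i)$. This $f$ solves \eqref{lin}, so $f=0$ by Proposition \ref{prop:bochner}, and $\psi=0$. The derivative is therefore invertible. By the implicit function theorem, the perturbed system has a solution for small $\varepsilon>0$. Proposition \ref{prop:semi} gives $\Lambda^\varepsilon(J,p)\geq0$, and then $\Lambda(J,p)>0$ by \eqref{pert}.
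\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MF}]
On the unit sphere $dd^cu=(\Delta u)\,\omega$. Put $\rho_j=\varrho_j/4\pi$ and
\[
\theta_i=\Bigl(2-\sum_ja_{ij}\rho_j-\Delta\log h_i\Bigr)\omega\geq0 .
\]
Taking $\mu_i$ proportional to $h_ie^{u_i}\omega$ gives a bijection between solutions of \eqref{MF} and of \eqref{LS}. Some $\theta_i$ is nonzero, so $Z$ is infinite. There are no cone points, so the data are stable by \eqref{cut} and irreducibility. Now apply Theorems \ref{thm:unique} and \ref{thm:exist}.
\end{proof}

\subsection{The case of two points}
\begin{proof}[Proof of Theorem \ref{thm:exist} $(\mathrm{ii})$]
Take $p=0$ and $q=\infty$, and write $\beta_i=\beta_i(0)$. For a rotation invariant tuple of finite entropy, let $m_i(t)\,dt$ be the law of $t=\log|z|^2$ under $\mu_i$, and let $P_i(t)=\int_{-\infty}^tm_i$. By \eqref{GP}, $\int|t|m_i<\infty$. The measure $\nu_i$ is proportional to $|z|^{-2\beta_i}(1+|z|^2)^{|\theta_i|-2}d\lambda$, and averaging over circles gives
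\begin{align}
\Ent(\mu_i,\nu_i)&=\int m_i\Bigl(\log m_i-(1-\beta_i)t+(2-|\theta_i|)\log(1+e^t)\Bigr)dt+\text{const},\label{rad1}\\
\varphi_j&=\int\Bigl(\max(t,s)-\log(1+e^s)\Bigr)m_j(s)\,ds-\log(1+e^t).\label{rad2}
\end{align}

Suppose that a solution exists, and normalize it. Rotations preserve the normalization, so the solution is rotation invariant by the proof of Theorem \ref{thm:unique}. By \eqref{fix}, \eqref{rad2} and \eqref{GB}, the function $m_i$ is positive, tends to $0$ at $\pm\infty$, and satisfies
\[
m_i'=m_i\Bigl(1-\beta_i-\sum_jb_{ij}P_j\Bigr).
\]
Multiply by $\rho_i$, integrate and sum over $i\in J$. Since $\int(m_iP_j+m_jP_i)\,dt=1$, we get
\[
\Lambda(J,0)=2\sum_{i\in J,\ j\notin J}c_{ij}\int m_iP_j\,dt .
\]
This is zero for $J=I$, and positive for $J\neq I$ by irreducibility.

Conversely, assume the stated conditions. Insert \eqref{rad1} and \eqref{rad2} into \eqref{HQ}. The terms with $\log(1+e^t)$ cancel by \eqref{GB}. A random variable with distribution function $P$ has mean $\int(\mathbf 1_{t>0}-P)\,dt$, and $\max(t,s)$ has distribution function $P_iP_j$. Since $\Phi_0(\mathbf 1_I)=\frac12\Lambda(I,0)=0$, we obtain
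\begin{equation}\label{radM}
\M(\mu)=\sum_i\rho_i\int m_i\log m_i\,dt+\int\Phi_0\bigl(P_1(t),\dots,P_N(t)\bigr)\,dt+\text{const}.
\end{equation}
This expression is invariant under translations of $t$. So when minimizing it we may assume $P_1(0)=\frac12$.

If $N=1$, then $\Phi_0=\frac12c_{11}P_1(1-P_1)$ with $c_{11}>0$. If $N\geq2$, then $\Phi_0$ is at least its multilinear interpolant, by separate concavity. Its values at the vertices other than $0$ and $\mathbf 1_I$ are at least some $c>0$. Hence, for every $i\neq1$,
\[
\Phi_0(P)\geq c\sum_{\varnothing\neq J\subsetneq I}\ \prod_{j\in J}P_j\prod_{j\notin J}(1-P_j)\geq c\bigl(P_1(1-P_i)+P_i(1-P_1)\bigr).
\]
In both cases there is $c'>0$ such that $\Phi_0(P)\geq c'\sum_iP_i$ when $P_1\leq\frac12$, and $\Phi_0(P)\geq c'\sum_i(1-P_i)$ when $P_1\geq\frac12$. Therefore
\[
\int\Phi_0(P)\,dt\geq c'\sum_i\int|t|\,m_i\,dt .
\]
Also $\int m_i\log m_i\geq-\varepsilon\int|t|m_i-C_\varepsilon$ for every $\varepsilon>0$. So along a minimizing sequence of invariant tuples with $P_1(0)=\frac12$, both $\int|t|m_i$ and $\int m_i\log m_i$ are bounded. By \eqref{rad1}, so is $H$. By Lemma \ref{lem:cont} and lower semicontinuity of $H$, a weak limit point minimizes $\M$ among invariant tuples. It is a solution by Lemma \ref{lem:EL}.
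\end{proof}

\subsection{Examples}
\begin{example}
Let $p_1,p_2,p_3$ be distinct points and $0<\beta<1$. Consider the system
\[
\Ric(\omega_1)=\omega_2+\omega_3+\beta\delta_{p_1},\quad\Ric(\omega_2)=\omega_3+\omega_1+\beta\delta_{p_2},\quad\Ric(\omega_3)=\omega_1+\omega_2+\beta\delta_{p_3}.
\]
Its matrix is indefinite, and \eqref{GB} gives $\rho_i=\rho:=1-\beta/2$. For $|J|=1,2,3$, the least values of $\Lambda(J,p)$ are $2\rho(1-\beta)$, $2\rho^2$ and $\rho\beta$ respectively. So the system has exactly one solution. Each of the three metrics has a single cone point, which is impossible for a metric of constant curvature.
\end{example}

\begin{example}\label{ex:sharp}
Take $N=2$, $a_{11}=a_{22}=0$, $a_{12}=1$ and $h_1=h_2=1$ in \eqref{MF}. Then $\theta_1=(2-\rho_2)\omega$, $\theta_2=(2-\rho_1)\omega$ and $\nu_i=\omega$. Let $\rho_2>2$ be arbitrary, and choose $\rho_1$ with
\[
\frac4{\rho_2}<\rho_1<\frac{\rho_2}{\rho_2-1}<2 .
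\]
This is possible because $(\rho_2-2)^2>0$. Only the first of the two mass bounds in Corollary \ref{cor:MF} fails, and by as little as we wish. The data are stable, since $\Lambda(\{i\},p)=2\rho_i$ and $\Lambda(I,p)=2(\rho_1+\rho_2-\rho_1\rho_2)>0$. By Proposition \ref{prop:coercive}, $\M$ has a minimizer, which is a solution.

Let $Y$ satisfy $\Delta Y=-2Y$ and $\int Y^2\omega=1$. For $\mu_i=(1+sx_iY)\omega$ we have
\[
\M(\mu)=\frac{s^2}2\bigl(\rho_1x_1^2+\rho_2x_2^2-\rho_1\rho_2x_1x_2\bigr)+O(s^3).
\]
Since $\rho_1\rho_2>4$, this takes negative values. The minimizer is therefore different from the solution $u=0$, and \eqref{MF} has at least two solutions.
\end{example}

\begin{remark}\label{rem:limits}
The two sign conditions correspond to the two sums in \eqref{CT2}. The first sum is convex because $\theta_i\geq0$, and the second because $a_{ij}\geq0$ for $i\neq j$. Neither condition can be dropped from Theorem \ref{thm:unique}. For the first, this is shown by Example \ref{ex:sharp}. For the second, the solutions of the $SU(3)$ Toda system with $\theta_i=0$ form a family of real dimension $8$ \cite{JW}, which is too large to be one orbit of the M\"obius group.
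\end{remark}

\end{document}
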